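\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\ii}{\mathrm{i}}

\title{\large\bf ON THE KPZ FIXED POINT FOR DIFFUSIONS WITH ONE-SIDED COLLISIONS IN AN ARBITRARY ENVIRONMENT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\sL$ be the generator of a one-dimensional diffusion and $\widehat{\sL}$ its dual. Consider particles that follow $\sL$ and $\widehat{\sL}$ alternately, each reflected upwards off its predecessor. This system appears at the edge of the interlacing arrays of Assiotis \cite{A}, and in the Brownian case it is Brownian last passage percolation. We prove that, for every $\sL$, its height function converges to the KPZ fixed point, from general initial conditions and jointly at several times. The height, space and time variables of the limit are given by three explicit sums over the Dirichlet eigenvalues of $\sL$. The only condition on the environment is that the third sum diverges, and this condition is necessary. No homogeneity, ergodicity, uniform ellipticity or slow variation is assumed. We deduce Tracy--Widom fluctuations for the top path of general non-intersecting diffusions, and quenched KPZ limits in random environments.
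\end{abstract}

\tableofcontents

\section{Introduction}

Brownian motions on the line, each reflected upwards off the previous one, form one of the basic models of the KPZ universality class. If they start together, the $N$-th particle has the law of the largest eigenvalue of a Hermitian Brownian motion \cite{Bar,GTW1}. From a general initial condition the system converges to the KPZ fixed point \cite{NQR}, the Markov process constructed by Matetski, Quastel and Remenik \cite{MQR}.

While studying the singular values of matrix Brownian motion with drift, Assiotis \cite{A} found a similar system for a general one-dimensional diffusion. It lives at the edge of an interlacing array, and its particles alternate between the diffusion and its dual. The coefficients of the diffusion are arbitrary functions of position and play the role of an environment. The asymptotic analysis of these models was left open; see \cite[Section 5.3 and Appendix B]{A}.

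In this work we show that the system converges to the KPZ fixed point in every environment. The environment may be periodic, random, degenerate or without any structure, and it may vary on the scale of the gaps between particles. It enters the limit only through a change of coordinates, which we read off from the Dirichlet spectrum of the generator.

Convergence to the KPZ fixed point is known for a number of translation invariant models, among them those of \cite{MQR,NQR,QS,Vir,ACH}. Much less is known when the motion depends on position. For some discrete models in inhomogeneous space, Tracy--Widom limits have been proved from the packed initial condition when the environment varies on the macroscopic scale \cite{BP,KPS,Pet}. A short-time limit in a general discrete environment is obtained in \cite{A3}. Quenched Tracy--Widom limits, again from a special initial condition, go back to \cite{GTW2}. For general initial conditions, Fredholm determinant formulae are available when the rates depend on the particle \cite{BLSZ,MR}, and for diffusions with polynomial coefficients \cite{A2}. The last paper is the closest to ours, and it leaves scaling limits for future work. To our knowledge, no convergence to the KPZ fixed point has been proved before in an arbitrary spatial environment.

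The proof starts from a determinant of the kind found by Sch\"utz \cite{Sch} and Warren \cite{War}; see also \cite{AOW}. We turn it into a Fredholm determinant by means of the hitting problem for a random walk. This idea is due to \cite{MQR}, and our contour form of the kernel resembles that of \cite{LL}. The main task is then to control the formula with no information about the coefficients. Three observations make this possible. First, up to errors bounded by an absolute constant, the walk has independent increments which are sums of Bernoulli variables, one for each Dirichlet eigenvalue. Second, there is a single pair of contours along which the contribution of each eigenvalue can be controlled separately. This is in the spirit of El Karoui's analysis of Wishart matrices \cite{ElK}. Third, the weight of the hitting paths is a supermartingale for the particle system, which controls distant particles. This is a relative of the exponential identity for stationary last passage percolation used in \cite{EJS}.

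We state the results in the following three subsections and prove them in Sections \ref{S2}, \ref{S3} and \ref{S4}.

\subsection{The particle system and its intrinsic coordinates}

Let $\mathsf{a}>0$ and $\mathsf{b}$ be smooth functions on an interval $(l,r)$, and put
\[
\sL=\mathsf{a}\frac{d^2}{dx^2}+\mathsf{b}\frac{d}{dx},\qquad
\widehat{\sL}=\mathsf{a}\frac{d^2}{dx^2}+(\mathsf{a}'-\mathsf{b})\frac{d}{dx}.
\]
Write $\sL_i=\sL$ for odd $i$ and $\sL_i=\widehat{\sL}$ for even $i$, and let $\mathsf{b}_i$ be the drift of $\sL_i$. Fix an integer $i_0$ and initial positions $x_{i_0}\le x_{i_0+1}\le\cdots$. We study the system
\begin{equation}\label{sde}
d\sx_i(t)=\sqrt{2\mathsf{a}(\sx_i(t))}\,d\mathsf{w}_i(t)+\mathsf{b}_i(\sx_i(t))\,dt+d\mathfrak{k}_i(t),\qquad \sx_i(0)=x_i,\qquad i\ge i_0 .
\end{equation}
The $\mathsf{w}_i$ are independent standard Brownian motions and $\mathfrak{k}_{i_0}\equiv0$. For $i>i_0$ the continuous non-decreasing process $\mathfrak{k}_i$ keeps $\sx_i\ge\sx_{i-1}$ and grows only when equality holds. The equations are solved one after another. We assume throughout that no particle reaches $l$ or $r$ in finite time. This holds if $l$ is inaccessible for $\sL_{i_0}$ and $r$ is inaccessible for both generators. The height function is
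\[
\sN_t(y)=\min\{i:\sx_i(t)\ge y\}\in\mathbb{Z}\cup\{\infty\}.
\]

Fix $\lambda>0$. For an interval $I=(x,y)$ with $l<x<y<r$, let $\mu_1<\mu_2<\cdots$ be the eigenvalues of $-\sL$ on $I$ with Dirichlet boundary conditions. Define
\[
p_j=\frac{\lambda}{\lambda+\mu_j},\qquad M(I)=\sum_jp_j,\qquad V(I)=\sum_jp_j(1-p_j),\qquad K(I)=\sum_jp_j^2(1-p_j).
\]
These are continuous in the endpoints of $I$, and $0\le K\le V\le M<\infty$. They are almost additive.

\begin{prop}\label{additive}
There is an absolute constant $C$ such that $|M(x,y')-M(x,y)-M(y,y')|\le C$ for all $\sL$, $\lambda$ and $x<y<y'$. The same holds for $V$ and $K$.
\end{prop}

Fix an origin $x_*$. Put $M(y)=M(x_*,y)$ for $y\ge x_*$ and $M(y)=-M(y,x_*)$ for $y<x_*$, and define $V(y)$ and $K(y)$ in the same way. Given a scale $\sigma>0$, the rescaled position and height are
\begin{equation}\label{coords}
\fu_t(y)=\frac{V(y)-\lambda t}{2\sigma^2},\qquad \fh_t(y)=\frac{M(y)-\lambda t-\frac12\sN_t(y)}{\sigma}.
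\end{equation}
The role of time will be played by $K(y)/\sigma^3$.

\subsection{Convergence to the KPZ fixed point}

Let $\mathcal{L}$ be the directed landscape \cite{DOV}. Let $f:\mathbb{R}\to[-\infty,\infty)$ be upper semicontinuous and bounded above by a multiple of $1+|u|$. By \cite[Corollary 4.2]{NQR}, the KPZ fixed point started from $f$ is
\[
\fH(\tau,v)=\sup_{u\in\mathbb{R}}\big(f(u)+\mathcal{L}(u,0;v,\tau)\big),\qquad\tau>0 .
\]
From now on all the data, namely $(l,r)$, $\sL$, $\lambda$, $x_*$, $\sigma$ and the initial configuration, may depend on an index $n\to\infty$, which we suppress.

\begin{defn}\label{conv}
We say that $\fh_0$ converges to $f$ on the sets $S=S_n$ if the following hold.
\begin{enumerate}
\item[(i)] If $y_n\in S_n$ and $\fu_0(y_n)\to u$ along a subsequence, then $\limsup\fh_0(y_n)\le f(u)$ along it.
\item[(ii)] If $f(u)>-\infty$, there are $y_n\in S_n$ with $\fu_0(y_n)\to u$ and $\fh_0(y_n)\to f(u)$.
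\end{enumerate}
\end{defn}

This is the local convergence of hypographs used in \cite{MQR}. Our main result is the following.

\begin{thm}\label{main}
Let $\sigma\to\infty$. Suppose that $\fh_0$ converges on $(l,r)$ to some $f\not\equiv-\infty$, and that $\fh_0\le C_0(1+|\fu_0|)$ with $C_0$ independent of $n$. For $k=1,\dots,m$ let $t_k$ be times and $J_k=[b_k,b_k']\subset(l,r)$ be intervals, possibly single points, such that
\begin{equation}\label{windows}
\frac{K(b_k)}{\sigma^3}\to\tau_k\in(0,\infty),\qquad \fu_{t_k}(b_k)\to\beta_k\in\mathbb{R},\qquad \fu_{t_k}(b_k')\to\beta_k'\in\mathbb{R},
\end{equation}
with $t_j=t_k$ whenever $\tau_j=\tau_k$. Then, in distribution,
\[
\Big(\max_{y\in J_k}\fh_{t_k}(y)\Big)_{k=1}^m\longrightarrow\Big(\max_{v\in[\beta_k,\beta_k']}\fH(\tau_k,v)\Big)_{k=1}^m .
\]
\end{thm}

\begin{rmk}
Single points give convergence of the finite-dimensional distributions in space and time. Intervals give local convergence of hypographs. Condition (\ref{windows}) only says where to look: one picks $b$ with $K(b)=\tau\sigma^3$ and observes the system near $b$ at time $V(b)/\lambda$. Smoothness of the coefficients serves to define (\ref{sde}), and no estimate depends on it.
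\end{rmk}

\begin{rmk}
The system (\ref{sde}) is the edge of the alternating construction in \cite[Section 5.1]{A}. Since $\sL$ is arbitrary, it may be replaced by any of the Doob transforms of \cite{A}, which gives all particles a common drift parameter. We do not treat distinct drift parameters. The alternation between $\sL$ and $\widehat{\sL}$ is essential to the proof.
\end{rmk}

\subsection{Tracy--Widom fluctuations}

Let $F_2$ be the GUE Tracy--Widom distribution function. In the next two statements $p_j$, $V$ and $K$ refer to an interval $(x_*,b)$, and $t=V/\lambda$.

\begin{cor}\label{TW}
Let $i_0=1$ and start all particles at $x_*$. Then
\[
K^{-1/3}\Big(\sum_jp_j^2-\tfrac12\sN_t(b)\Big)
\]
converges in distribution to $F_2$ if and only if $K\to\infty$.
\end{cor}

Suppose now that $(l,r)=(0,\infty)$, that $0$ is an entrance and $\infty$ a natural boundary for $\sL$, and that $\sL$ and $\widehat{\sL}$ satisfy the Yamada--Watanabe condition of \cite[Section 4.1]{A}. Let $\mathsf{z}_1<\dots<\mathsf{z}_N$ be the non-intersecting $\sL$-diffusions of \cite[Section 5.1]{A}. They are the Doob transform of the Karlin--McGregor semigroup by the harmonic function $\mathfrak{h}^{(N)}$ constructed there. For squared Bessel processes they are the eigenvalues of the Laguerre matrix diffusion.

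\begin{cor}\label{top}
Start $\mathsf{z}$ from any ordered configuration with $\mathsf{z}_N(0)\le x_*$. Suppose that $K\to\infty$, that $\sup_{x<x_*}M(x,x_*)=o(K^{1/3})$, and that $K^{-1/3}(\sum_jp_j^2-N)\to s$. Then $\mathbb{P}(\mathsf{z}_N(t)<b)\to F_2(s)$.
\end{cor}

Finally, in a fixed environment with bounded coefficients the exponents are the usual ones.

\begin{cor}\label{bounded}
Fix $\lambda$, $x_*$ and a generator on $\mathbb{R}$ with $\mathsf{a}$, $1/\mathsf{a}$ and $\mathsf{b}$ bounded. Then $M(y)$, $V(y)$ and $K(y)$ are of exact order $y$ as $y\to\infty$. Hence Theorem \ref{main} applies with $\sigma=T^{1/3}$ at times of order $T$. If $(\mathsf{a},\mathsf{b})$ is a stationary ergodic process with deterministic bounds, then $K(y)/y$ tends almost surely to a constant $k_\lambda>0$. For almost every environment, Corollary \ref{TW} then holds as $b\to\infty$ with $K$ replaced by $k_\lambda b$.
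\end{cor}

\paragraph{Organisation of the paper} Section \ref{S2} proves Proposition \ref{additive}, introduces the random walk and derives the Fredholm determinant. Section \ref{S3} proves Theorem \ref{main}, and Section \ref{S4} proves the corollaries.

\section{The particle system and its intrinsic coordinates: proofs}\label{S2}

Replacing $\sL$ by $\sL/\lambda$ and $t$ by $\lambda t$, we take $\lambda=1$ in this section and the next. Let $\mathfrak{s}'=\exp(-\int\mathsf{b}/\mathsf{a})$ and $\mathfrak{m}=1/(\mathsf{a}\mathfrak{s}')$ be the scale and speed densities. Put $\rho_i=\mathfrak{s}'$ for odd $i$ and $\rho_i=\mathfrak{m}$ for even $i$. With $\partial_i=\rho_i^{-1}\frac{d}{dx}$ we have $\sL_i=\partial_{i-1}\partial_i$.

We call the environment \emph{tame} if $(l,r)=\mathbb{R}$ and $\rho_0=\rho_1=1$ outside a compact set. We assume this until Section \ref{S33}, where the assumption is removed. It is harmless for Proposition \ref{additive}, which is a local statement.

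\subsection{Background on transfer matrices}

A \emph{tower} is a sequence of functions $(F_i)_{i\in\mathbb{Z}}$ with $\partial_iF_i=F_{i-1}$. For a tower, $\sL_iF_i=F_{i-2}$.

A \emph{path} on $[x,y]$ is a non-decreasing, right-continuous, integer-valued function $\eta$ with unit jumps. A path that starts at level $q$ and jumps at $\zeta_1<\dots<\zeta_d$ has weight $\prod_{k}\rho_{q+k}(\zeta_k)\,d\zeta_k$. The weight is unchanged when an even integer is added to $\eta$. Let $U_{x,y}(p,q)$ be the total weight of paths from level $q$ at $x$ to level $p$ at $y$. It vanishes for $p<q$ and equals $1$ for $p=q$.

For $w\in\mathbb{C}\setminus(-\infty,0]$ and parities $e\in\mathbb{Z}/2$, consider the equations
\begin{equation}\label{dirac}
(\psi^e)'=\sqrt{w}\,\rho_e\,\psi^{e-1},\qquad(\varphi^e)'=-\sqrt{w}\,\rho_{e+1}\,\varphi^{e+1}.
\end{equation}
All powers are principal. The fundamental matrix of the first system is
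\[
\sU^{e,e'}_{x,y}(w)=\sum_{d\ge0,\ d\equiv e-e'}w^{d/2}\,U_{x,y}(e'+d,e').
\]
Its columns solve the first system in $y$, and its rows solve the second in $x$. Let $\psi(x;w)$ be the solution with $\psi^0=\psi^1=e^{\sqrt{w}x}$ near $-\infty$. Let $\varphi(x;w)$ be the solution with $\varphi^0=\varphi^1$ proportional to $e^{-\sqrt{w}x}$ near $+\infty$. The quantity $\psi^0\varphi^0+\psi^1\varphi^1$ does not depend on $x$. It is non-zero by the next proof, and we normalise it to be $1$.

Put $\Psi_i=w^{-i/2}\psi^i$ and $\Phi_i=w^{i/2}\varphi^i$. Then $\Psi$ is a tower and $\Phi_i'=-\rho_{i+1}\Phi_{i+1}$. For $x\le y$,
\begin{equation}\label{dyson}
\Psi_p(y)=\sum_qU_{x,y}(p,q)\Psi_q(x),\qquad\Phi_q(x)=\sum_p\Phi_p(y)U_{x,y}(p,q).
\end{equation}
For an interval $I$ define
\[
D_I(w)=\prod_j(1-p_j+p_jw).
\]
The first three derivatives of $\theta\mapsto\log D_I(e^\theta)$ at $0$ are $M(I)$, $V(I)$ and $V(I)-2K(I)$.

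Let $F$ and $G$ be analytic and zero-free on $\mathbb{C}\setminus(-\infty,0]$, and positive on $(0,\infty)$. We write $F\approx G$ if $|\arg(F/G)|$ is bounded by an absolute constant. In that case $\theta\mapsto\log(F/G)(e^\theta)$ has bounded imaginary part in the strip $|\Im\theta|<\pi$. By interior estimates for harmonic functions,
\begin{equation}\label{approx}
\frac{d^j}{d\theta^j}\log\frac{F}{G}(e^\theta)=O(1)\qquad\text{for }|\Im\theta|\le\tfrac{2\pi}{3},\ \ j=1,2,3,
\end{equation}
with absolute constants. In particular $F(w)/F(1)=e^{O(|\log w|)}G(w)/G(1)$ for $|\arg w|\le2\pi/3$.

\begin{lem}\label{spectral}
Let $x<y<y'$, and let $e,e'$ be parities.
\begin{enumerate}
\item[(a)] There are $\delta\in\{0,1\}$ and $q_j\in(0,1)$ such that $\sU^{e,e'}_{x,y}(w)/\sU^{e,e'}_{x,y}(1)=w^{\delta/2}\prod_j(1-q_j+q_jw)$.
\item[(b)] We have $\psi^0(x)\approx\psi^1(x)$, $\varphi^0(x)\approx\varphi^1(x)$, $\psi^0(x)\varphi^0(x)\approx1$, and
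\begin{gather*}
\sU^{e,e'}_{x,y}\approx D_{(x,y)},\qquad D_{(x,y')}\approx D_{(x,y)}D_{(y,y')},\\
\psi^0(y)\approx D_{(x,y)}\psi^0(x),\qquad\varphi^0(x)\approx D_{(x,y)}\varphi^0(y).
\end{gather*}
\end{enumerate}
\end{lem}

\begin{proof}
A non-zero solution of the first system in (\ref{dirac}) satisfies
\[
\frac{d}{dx}\Re\big(\psi^1\overline{\psi^0}\big)=\Re\sqrt{w}\,\big(\rho_1|\psi^0|^2+\rho_0|\psi^1|^2\big)>0 .
\]
For the second system the analogous derivative is negative. Hence the ratio of the two components has positive real part for each of the following: $\psi$, $\varphi$, a column of $\sU_{x,y}$ and a row of $\sU_{x,y}$. In particular no component vanishes, and the two components are equivalent under $\approx$.

The function $w^{-\delta/2}\sU^{e,e'}_{x,y}(w)$, where $\delta\equiv e-e'$, is entire of order at most $1/2$. It is positive at $0$ and has no zeros off the negative axis. Hadamard's theorem gives (a). As a function of $y$, the entry $\sU^{1,0}_{x,y}$ solves $\sL g=wg$ with $g(x)=0$. By Sturm--Liouville theory the zeros of $w^{-1/2}\sU^{1,0}_{x,y}(w)$ are therefore simple and located at the points $-\mu_j$. So all four entries are $\approx D_{(x,y)}$.

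If $A^1/A^0$ and $B^1/B^0$ have positive real parts, their product avoids $(-\infty,0]$. Hence $A^0B^0+A^1B^1$ is non-zero and $\approx A^0B^0$. Apply this to $\psi^0\varphi^0+\psi^1\varphi^1$ and to the identities $\sU_{x,y'}=\sU_{y,y'}\sU_{x,y}$, $\psi(y)=\sU_{x,y}\psi(x)$ and $\varphi(x)=\varphi(y)\sU_{x,y}$. This gives the rest of (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{additive}]
Apply (\ref{approx}) at $\theta=0$ to $D_{(x,y')}\approx D_{(x,y)}D_{(y,y')}$.
\end{proof}

We use Proposition \ref{additive} freely from now on. In particular, $M$, $V$, $K$, $M-V$ and $V-K$ are non-decreasing functions of $y$ up to an error $O(1)$.

\subsection{The random walk}

Given an interval $[a,b']$, let $\mathbf{P}$ be the measure on paths with $\eta(a)\in\{0,1\}$ whose density with respect to the weight is $\psi^{\eta(a)}(a;1)\varphi^{\eta(b')}(b';1)$. By our normalisation it is a probability measure. We write $\mathbf{E}$ for its expectation and put
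\[
\xi(y)=\tfrac12\eta(y)-M(a,y).
\]
Given the parities of $\eta$ at finitely many points, the increment processes between consecutive points are independent. If the parities at consecutive points $c<c'$ are $e'$ and $e$, then $\frac12(\eta(c')-\eta(c))$ has generating function $\sU^{e,e'}_{c,c'}(w)/\sU^{e,e'}_{c,c'}(1)$. By Lemma \ref{spectral} and (\ref{approx}), it is a constant plus a sum of independent Bernoulli variables. Its mean is $M(c,c')+O(1)$ and its variance is $V(c,c')+O(1)$.

\begin{lem}\label{walk}
(a) Let $[c,c']\subset[a,b']$ and $\theta>0$. Conditionally on the parities at $c$ and $c'$,
\[
\mathbf{E}\exp\Big(\theta\sup_{y\in[c,c']}|\xi(y)-\xi(c)|\Big)\le C\exp\big(C\theta+(V(c,c')+C)(e^\theta-1-\theta)\big),
\]
where $C$ is absolute. The same holds with $\xi(c')$ in place of $\xi(c)$.

(b) Let $\sigma\to\infty$ and $a\le a'<b\le b'$, with $V(a,a')$ and $V(b,b')$ of order at most $\sigma^2$. Then $\xi$ can be coupled with independent standard Brownian motions $B$ and $\tilde B$ so that, in probability,
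\[
\sup_{y\in[a,a']}\Big|\frac{\xi(y)}{\sigma}-B\Big(\frac{V(a,y)}{\sigma^2}\Big)\Big|+\sup_{y\in[b,b']}\Big|\frac{\xi(b')-\xi(y)}{\sigma}-\tilde B\Big(\frac{V(y,b')}{\sigma^2}\Big)\Big|\to0 .
\]
\end{lem}

\begin{proof}
(a) Let $m_y$ be the conditional expectation of $\xi(c')-\xi(c)$ given the end parities and the path on $[c,y]$. It is a martingale, and the description above shows that $m_y=\xi(y)-\xi(c)+O(1)$. Doob's $L^p$ inequality for $e^{\pm\theta m_y/p}$, with $p\to\infty$, gives $\mathbf{E}\sup_ye^{\pm\theta m_y}\le e\,\mathbf{E}e^{\pm\theta m_{c'}}$. A centred Bernoulli variable $X$ satisfies $\mathbf{E}e^{\pm\theta X}\le\exp(\mathrm{Var}(X)(e^\theta-1-\theta))$, and the bound follows. For the second version, reveal the path from right to left.

(b) Cut the two windows into $O(1/\epsilon)$ intervals with $V\le\epsilon\sigma^2+O(1)$. Condition on the parities at all the cut points. The increments of $\xi/\sigma$ over these intervals are then independent, and asymptotically Gaussian with the stated variances by Lindeberg's theorem. Apply (a) with $\theta=1/(\sigma\sqrt{\epsilon})$. For large $\sigma$, the probability that $\xi/\sigma$ oscillates by more than $\epsilon^{1/4}$ in some interval is $O(\epsilon^{-1}\exp(-\epsilon^{-1/4}/2))$. Now let $\epsilon\to0$.
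\end{proof}

\subsection{The Fredholm determinant}

Let $\mathcal{C}$ be the upward oriented contour, symmetric about the real axis, whose upper half is the segment from $1$ to $1+e^{\ii\pi/3}$ followed by the ray in direction $e^{7\ii\pi/12}$. On it $|w|\ge1$ and $|\arg w|<7\pi/12$.

Fix $N\ge i_0$ and restrict all matrices to the labels $i_0,\dots,N$. Put $U_{y,x}=U_{x,y}^{-1}$ for $x<y$, so that $U_{y,y'}U_{x,y}=U_{x,y'}$ for all $x,y,y'$. Let $S$ be the shift, $(SF)_i=F_{i-1}$. Then $S^2$ commutes with every $U_{x,y}$.

\begin{lem}\label{schutz}
Let $t>0$ and $x_N<y_{i_0}\le\dots\le y_N$. Then
\[
\mathbb{P}\big(\sx_j(t)<y_j\text{ for }i_0\le j\le N\big)=\det(\mathsf{G}-\mathsf{R}),
\]
where
\[
\mathsf{G}_{ij}=\big(e^{tS^2}U_{y_j,x_i}\big)(i,j),\qquad\mathsf{R}_{ij}=\frac1{2\pi\ii}\int_{\mathcal{C}}e^{tw}\Psi_i(x_i;w)\Phi_j(y_j;w)\frac{dw}{w}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{spectral}, $\psi^i(x)\varphi^j(y)\approx1/D_{(x,y)}$ for $x<y$. By the Liouville--Green asymptotics this decays like $e^{-c\sqrt{|w|}}$ in $|\arg w|\le2\pi/3$. So the integral converges, and the determinant is continuous in $y$.

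Suppose first that $y_j+\epsilon<y_{j+1}$ for all $j$. Let $\nu_j$ be a smooth probability density supported in $(y_j,y_j+\epsilon)$, and put $f_j(x)=\int_x^\infty\nu_j$. Let $g^j$ be the tower with $g^j_j=f_j$ that vanishes on $[y_j+\epsilon,\infty)$. Define
\[
u(t,x)=\det\Big(\big(e^{t\sL_i}g^j_i\big)(x_i)\Big)_{i,j=i_0}^N .
\]
We have $\partial_i\sL_i=\sL_{i-1}\partial_i$. By uniqueness of solutions of polynomial growth for parabolic equations, $e^{t\sL_i}$ therefore maps towers of polynomial growth to towers. Thus $\partial_tu=\sum_i\sL_iu$, where $\sL_i$ acts on $x_i$. Also $\partial u/\partial x_i=0$ when $x_i=x_{i-1}$, since two rows are then proportional.

We claim that $u(0,x)=\prod_jf_j(x_j)$ for ordered $x$. A permutation $\pi\neq\mathrm{id}$ has indices $i<i'$ with $\pi(i')\le i<\pi(i)$. Its term can be non-zero only if $x_i\ge y_{\pi(i)}$ and $x_{i'}\le y_{\pi(i')}+\epsilon$. This contradicts $x_i\le x_{i'}$, and the claim follows. The derivatives of $u$ grow polynomially, so It\^o's formula gives $u(t,x)=\mathbb{E}\prod_jf_j(\sx_j(t))$.

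Now write $g^j=\Pi^j-r^j$. Here $\Pi^j_i(x)=\int\nu_j(y)U_{y,x}(i,j)\,dy$, and $r^j$ is the tower with $r^j_j=1-f_j$ that vanishes on $(-\infty,y_j]$. The tower $\Pi^j$ vanishes below level $j$, so $e^{t\sL_i}\Pi^j_i=\sum_d\frac{t^d}{d!}\Pi^j_{i-2d}$. At $x_i$ this is the $\nu_j$-average of $\mathsf{G}_{ij}$.

The bounded solution of $(w-\sL_j)g=\mathbf{1}_{(y,\infty)}$ equals $w^{-1}\varphi^j(y)\psi^j(x)$ for $x<y$, and $w^{-1}(1-\psi^{j+1}(y)\varphi^{j+1}(x))$ for $x>y$. Indeed, the values and derivatives match at $y$ by (\ref{dirac}) and the normalisation. Inverting the Laplace transform gives, for $x<y_j$ and $i=j$,
\[
\big(e^{t\sL_i}r^j_i\big)(x)=\int\nu_j(y)\,\frac1{2\pi\ii}\int_{\mathcal{C}}e^{tw}\Psi_i(x;w)\Phi_j(y;w)\frac{dw}{w}\,dy .
\]
Both sides are towers on $(-\infty,y_j)$ that vanish at $-\infty$. So the identity holds for all $i$.

Finally, let the $\nu_j$ concentrate at the given points from the right. This proves the formula for the event $\{\sx_j(t)\le y_j\text{ for all }j\}$. Continuity in $y$ gives it for strict inequalities.
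\end{proof}

To invert $\mathsf{G}$ we use two towers that depend on $x=(x_{i_0},\dots,x_N)$ and on $w$:
\begin{equation}\label{AZ}
A_i=\Psi_i\quad(i<i_0),\qquad A_i(y)=\int_{x_i}^y\rho_iA_{i-1}\quad(i_0\le i\le N),\qquad Z_i=\Psi_i-A_i .
\end{equation}
We say that a path \emph{hits} $x$ if $\eta(x_i)\ge i$ for some $i$. Let $a\le x_{i_0}$, and multiply the weight of each path by $\Psi_{\eta(a)}(a;w)$. A path ending at level $p$ fails to hit $x$ exactly when, for each $i_0\le i\le p$, its jump to level $i$ occurs after $x_i$. By (\ref{dyson}) we obtain, for $i_0\le p\le N$ and $y\ge x_p$:
\begin{equation}\label{hit}
\begin{minipage}{0.85\textwidth}
among the paths on $[a,y]$ ending at level $p$, those that hit $x$ have total weight $Z_p(y)$, and the others have total weight $A_p(y)$.
\end{minipage}
\end{equation}

\begin{prop}\label{formula}
Let all particles start in $[a,a']$, and let $a'<b\le b'$ and $t>0$. Let $\gamma:[b,b']\to\mathbb{Z}\cup\{-\infty\}$ be upper semicontinuous, with $\max\gamma\ge i_0$. For a path $\eta$ on $[a,b']$ put
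\[
P=\Big\lceil\tfrac12\min_{[a,a']}(\sN_0-\eta)\Big\rceil,\qquad Q=\Big\lfloor\tfrac12\max_{[b,b']}(\gamma-\eta)\Big\rfloor .
\]
Then
\[
\mathbb{P}\big(\sN_t>\gamma\text{ on }[b,b']\big)=\det(I-\mathcal{K}):=\sum_{d\ge0}\frac{(-1)^d}{d!}\int_{\mathcal{C}^d}\det\big(\mathcal{K}(w_i,w_j)\big)_{i,j=1}^d\prod_{i=1}^d\frac{dw_i}{2\pi\ii},
\]
where, for any $z_0\in(0,1)$,
\begin{multline*}
\mathcal{K}(w,w')=\frac1{2\pi\ii\,w}\oint_{|z|=z_0}\frac{e^{t(w-z)}}{(1-z/w)(1-z/w')}\\
\times\mathbf{E}\bigg[\Big(\frac z{w'}\Big)^{P}\Big(\frac wz\Big)^{Q}\frac{\Psi_{\eta(a)}(a;w')\,\Phi_{\eta(b')}(b';w)}{\Psi_{\eta(a)}(a;1)\,\Phi_{\eta(b')}(b';1)}\bigg]\frac{dz}z .
\end{multline*}
\end{prop}

\begin{proof}
Let $N=\max\gamma$ and $y_j=\min\{y:\gamma(y)\ge j\}$. The event is then that of Lemma \ref{schutz}. We have
\[
\mathsf{G}=\mathsf{G}_1U_{b,a'}e^{tS^2}\mathsf{G}_2,\qquad\mathsf{G}_1(i,p)=U_{a',x_i}(i,p),\qquad\mathsf{G}_2(q,j)=U_{y_j,b}(q,j),
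\]
and all the factors are unitriangular. Let $\boldsymbol\Psi(w)$ be the column $(\Psi_i(x_i;w))_i$ and $\boldsymbol\Phi(w)$ the row $(\Phi_j(y_j;w))_j$. Then $\det(\mathsf{G}-\mathsf{R})=\det(I-\mathsf{G}^{-1}\mathsf{R})$ is the Fredholm determinant of the finite rank kernel
\begin{equation}\label{finite}
\frac{e^{tw}}{w}\,\big(\boldsymbol\Phi(w)\mathsf{G}_2^{-1}\big)\;e^{-tS^2}U_{a',b}\;\big(\mathsf{G}_1^{-1}\boldsymbol\Psi(w')\big).
\end{equation}

Take the tower $Z$ at the parameter $w'$. It vanishes below level $i_0$ and satisfies $Z_i(x_i)=\Psi_i(x_i)$. Hence $\mathsf{G}_1^{-1}\boldsymbol\Psi(w')=(Z_p(a'))_p$. By (\ref{hit}), its $p$-th entry is the weight, including the factor $\Psi_{\eta(a)}(a;w')$, of the paths on $[a,a']$ that end at level $p$ and satisfy $\eta\ge\sN_0$ somewhere.

For the other factor, put $\tilde A_j=\Phi_j$ for $j>N$ and $\tilde A_j(y)=\int_y^{y_j}\rho_{j+1}\tilde A_{j+1}$ for $j\le N$. Then $\Phi-\tilde A$ satisfies the same differential equations as $\Phi$, vanishes above level $N$, and equals $\Phi_j$ at $(j,y_j)$. Hence $\boldsymbol\Phi(w)\mathsf{G}_2^{-1}=(\Phi_q(b)-\tilde A_q(b))_q$. As in (\ref{hit}), its $q$-th entry is the weight, including the factor $\Phi_{\eta(b')}(b';w)$, of the paths on $[b,b']$ that start at level $q$ and satisfy $\eta\le\gamma$ somewhere.

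Paths of the first kind end at a level $p\ge i_0$, and paths of the second kind start at a level $q\le N$. The middle matrix in (\ref{finite}) is lower triangular. We may therefore sum over all $p,q\in\mathbb{Z}$.

Expand $e^{-tS^2}=\sum_d\frac{(-t)^d}{d!}S^{2d}$. Each term of (\ref{finite}) consists of three paths, on $[a,a']$, $[a',b]$ and $[b,b']$, with a gap of height $2d$ at $b$. These are the pieces of $\eta+2m$, $\eta+2m$ and $\eta+2m'$, for a unique path $\eta$ on $[a,b']$ with $\eta(a)\in\{0,1\}$ and unique integers with $m'-m=d$. The two constraints become $m\ge P$ and $m'\le Q$. The shifts multiply the boundary factors by $(w')^{-m}w^{m'}$. It remains to use
\[
\sum_{P\le m\le m'\le Q}\frac{(-t)^{m'-m}}{(m'-m)!}\frac{w^{m'}}{(w')^m}=\frac1{2\pi\ii}\oint_{|z|=z_0}\frac{e^{-tz}(z/w')^P(w/z)^Q}{(1-z/w)(1-z/w')}\frac{dz}z .
\]
All the sums converge absolutely, because the number of jumps of $\eta$ has exponential moments of every order.
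\end{proof}

\section{Convergence to the KPZ fixed point: proofs}\label{S3}

We first treat a single time and particles that start in a bounded window. We then show that distant particles have no effect, and finally pass to several times. In this section $C$ and $c$ are positive constants that do not depend on $n$, and $n$ is large.

\subsection{Initial conditions in a bounded window}

For an interval $I$ and a time $t$ define
\[
F_I(w)=\frac{e^{t(w-1)}w^{M(I)-t}}{D_I(w)} .
\]
For $w\in\mathcal{C}$ let $s=s(w)$ be the arc length from $1$ to $w$.

\begin{lem}\label{descent}
Suppose that $V(I)-t=O(\sigma^2)$ and $K(I)/\sigma^3\to\tau\in(0,\infty)$. Then, locally uniformly in $\omega\in\mathbb{C}$,
\begin{equation}\label{taylor}
\log F_I\Big(1+\frac\omega\sigma\Big)=\frac{\tau\omega^3}{3}-\frac{V(I)-t}{2\sigma^2}\,\omega^2+o(1).
\end{equation}
Moreover, for $w\in\mathcal{C}$,
\[
|F_I(w)|\le\exp\big(C\sigma^2\min(s^2,s)-c\sigma^3\min(s^3,s)\big).
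\]
\end{lem}

\begin{proof}
We have $\log F_I(w)=(t-V(I))(w-1-\log w)+\sum_jf_{p_j}(w)$, where
\[
f_p(w)=p(1-p)(w-1)-\log(1-p+pw)+p^2\log w .
\]
With $u=w-1$, a direct computation gives $f_p(1)=0$ and
\[
f_p'(w)=p^2(1-p)\,\frac{u^2}{(1+u)(1+pu)} .
\]
This proves (\ref{taylor}). Since $|w-1-\log w|\le C\min(s^2,s)$ on $\mathcal{C}$, it now suffices to show that
\begin{equation}\label{slope}
\Re\frac{u^2\,dw/ds}{(1+u)(1+pu)}\le-c\min(s^2,1)
\end{equation}
for all $p\in[0,1]$ on the upper half of $\mathcal{C}$.

On the segment, $u^2\,dw/ds=-s^2$, and the arguments of $1+u$ and $1+pu$ lie in $[0,\pi/6]$. So the fraction has argument in $[2\pi/3,\pi]$ and modulus at least $s^2/4$.

On the ray, $|u|\ge1$, so the modulus is at least $1/4$. The argument is
\[
\tfrac{7\pi}{12}+\big(\arg u-\arg w\big)+\big(\arg u-\arg(1+pu)\big).
\]
The first bracket is the angle subtended at $w$ by $[0,1]$. It is at most $\arcsin(1/|w|)<\pi/4$, since $|w|\ge\sqrt3$. The second bracket lies between $0$ and $\arg u\le7\pi/12$. So the argument lies in $[7\pi/12,17\pi/12]$, and (\ref{slope}) follows.
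\end{proof}

\begin{prop}\label{compact}
Let $\sigma\to\infty$. Suppose that all particles start in $[a,a']$, where $\fu_0(a)$ and $\fu_0(a')$ converge, and that $\fh_0$ converges on $[a,a']$ to $f$. Suppose that (\ref{windows}) holds with all $t_k=t$ and all $\tau_k=\tau$. Then the conclusion of Theorem \ref{main} holds.
\end{prop}

\begin{proof}
Moving the origin to $a$ changes $\fu$ by a constant, up to $o(1)$, and changes $K$ by $O(\sigma^2)$. It changes $\fh$ by a constant, which can be removed up to $o(1)$ by an even shift of the labels. Since $\mathcal{L}$ is invariant under spatial translations, we may assume $x_*=a$.

Let $\alpha=\lim\fu_0(a')$. Let $[b,b']$ be the convex hull of the $J_k$, and $[\beta,\beta']$ that of the $[\beta_k,\beta_k']$. For large $n$ we have $a'<b$. Both $K(a,b')$ and $K(a',b)$ are asymptotic to $\tau\sigma^3$. By Definition \ref{conv}(i), $\fh_0\le C$ on $[a,a']$.

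Fix real numbers $\ell_k$. The event $\{\max_{J_k}\fh_t<\ell_k\text{ for all }k\}$ is that of Proposition \ref{formula}, with
\[
\gamma(y)=\max_{k:\,y\in J_k}\big\lfloor2(M(y)-t-\sigma\ell_k)\big\rfloor .
\]
(If $\max\gamma<i_0$, the event is certain and the kernel vanishes, so the formula still holds.) We show that the determinant has a limit that does not depend on the environment, and then identify this limit.

\medskip\noindent\emph{Step 1: rewriting the kernel.} Put $X=-P$ and $Y=Q+t+\xi(b')$. By the definitions,
\begin{equation}\label{XY}
X=\max_{y\in[a,a']}\big(\sigma\fh_0(y)+\xi(y)\big)+O(1),\qquad
Y=\max_k\max_{y\in J_k}\big(\xi(b')-\xi(y)-\sigma\ell_k\big)+O(1).
\end{equation}
Multiply $\mathcal{K}(w,w')$ by $\psi^0(a;w)/\psi^0(a;w')$, which leaves the determinant unchanged. Condition on the parities at $a,a',b,b'$, and average over the increment on $[a',b]$. The kernel becomes
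\begin{equation}\label{kernel}
\frac{F_{(a,b')}(w)}{2\pi\ii\,w}\oint_{|z|=z_0}\frac{\mathbf{E}\big[\varepsilon\,G(z)\,z^{\xi(a')}(w'/z)^X\,z^{\xi(b')-\xi(b)}(w/z)^Y\big]}{(1-z/w)(1-z/w')}\frac{dz}z .
\end{equation}
Here $\varepsilon$ and $G$ depend on the path only through the four parities:
\begin{align*}
\varepsilon&=D_{(a,b')}(w)\,(w')^{-\eta(a)/2}\,\frac{\psi^{\eta(a)}(a;w')}{\psi^0(a;w')}\,\frac{\psi^0(a;w)\,\varphi^{\eta(b')}(b';w)}{\psi^{\eta(a)}(a;1)\,\varphi^{\eta(b')}(b';1)},\\
G(z)&=e^{-t(z-1)}z^{t+M(a')-M(b)}\,\frac{\sU^{\eta(b),\eta(a')}_{a',b}(z)}{\sU^{\eta(b),\eta(a')}_{a',b}(1)} .
\end{align*}
Lemma \ref{spectral} and (\ref{approx}) give
\begin{equation}\label{eps}
\varepsilon=e^{O(|\log w|+|\log w'|)},\qquad G(z)=\frac{e^{O(|\log z|)}}{F_{(a',b)}(z)}\quad\text{for }|\arg z|\le\tfrac{2\pi}3 .
\end{equation}

\noindent\emph{Step 2: bounds.} Take $z_0=e^{-\kappa/\sigma}$, with $\kappa\ge1$ to be chosen, and write $z=z_0e^{\ii\vartheta}$. For $q\in(0,1)$,
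\[
\frac{|1-q+qz|^2}{(1-q+qz_0)^2}=1-2v_q(1-\cos\vartheta),\qquad v_q=\frac{z_0\,q(1-q)}{(1-q+qz_0)^2}.
\]
With the $q_j$ of Lemma \ref{spectral}(a) for the entry of $\sU_{a',b}$ in $G$, this gives
\[
|G(z)|\le G(z_0)\exp\Big(-\Big(\sum_jv_{q_j}-z_0t\Big)(1-\cos\vartheta)\Big).
\]
The sum $\sum_jv_{q_j}$ is the second derivative of the logarithm of that entry with respect to $\log z$, taken at $z_0$. By (\ref{approx}), the $q_j$ may be replaced by the $p_j$ of $(a',b)$ at a cost $O(1)$. Using $(1-x)^{-2}\ge1+2x$, we get
\[
\sum_jv_{q_j}-z_0t\ge z_0\big(V(a',b)-t+2(1-z_0)K(a',b)\big)-C .
\]
Since $V(a',b)-t=O(\sigma^2)$, we can fix $\kappa$ so large that the right side is at least $\sigma^2$. By (\ref{taylor}) and (\ref{eps}), $G(z_0)$ is bounded. Hence
\begin{equation}\label{circle}
|G(z)|\le Ce^{-c\sigma^2\vartheta^2},\qquad|\vartheta|\le\pi .
\end{equation}

Write $\Omega(w)$ for any function of the form $C\exp(C\sigma^2\min(s^2,s))$. Put $S_1=\sup_{[a,a']}|\xi-\xi(a)|$ and $\theta=\log|w'|+2\kappa/\sigma$. Since $|w'/z|>1$ and $\fh_0\le C$, (\ref{XY}) gives
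\[
\big|z^{\xi(a')}(w'/z)^X\big|\le\exp\big(\theta(S_1+C\sigma)\big).
\]
Both $\sigma\theta$ and $\sigma^2(e^\theta-1-\theta)$ are at most $C+C\sigma^2\min(s^2,s)$, where $s=s(w')$. By Lemma \ref{walk}(a), the conditional expectation of the last display given the parities is at most $\Omega(w')$. The second version of Lemma \ref{walk}(a) gives in the same way the bound $\Omega(w)$ for $z^{\xi(b')-\xi(b)}(w/z)^Y$. These two factors are independent given the parities.

We also have $|\varepsilon|\le\Omega(w)\Omega(w')$, and $|1-z/w|\ge c/\sigma$ for $w\in\mathcal{C}$. Combining these bounds with (\ref{circle}) and Lemma \ref{descent}, we find that (\ref{kernel}) is at most
\[
\sigma\,\Omega(w)\,\Omega(w')\exp\big(-c\sigma^3\min(s(w)^3,s(w))\big)
\]
in modulus. For large $n$ we have $\Omega(w)^2e^{-c\sigma^3\min(s^3,s)}\le Ce^{-\sigma s}$. By Hadamard's inequality, the integrand of the $d$-th term of the Fredholm series is therefore at most $C^dd^{d/2}\prod_i\sigma e^{-\sigma s(w_i)}$. So we may pass to the limit term by term, under the integrals, in the variables $\sigma(w_i-1)$.

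\medskip\noindent\emph{Step 3: the limit.} Put $w=1+\omega/\sigma$, $w'=1+\omega'/\sigma$ and $z=e^{v/\sigma}$. By Lemma \ref{walk}(b), (\ref{XY}) and the convergence of $\fh_0$, the vector $\sigma^{-1}(\xi(a'),X,\xi(b')-\xi(b),Y)$ converges in law to $(B(2\alpha),X_\infty,\tilde B(2\beta'-2\beta),Y_\infty)$, where
\[
X_\infty=\max_{u\in[0,\alpha]}\big(f(u)+B(2u)\big),\qquad Y_\infty=\max_k\max_{u\in[\beta_k,\beta_k']}\big(\tilde B(2\beta'-2u)-\ell_k\big).
\]
The value $X_\infty=-\infty$ causes no difficulty, because $\Re(\omega'-v)>0$. Lemma \ref{walk}(a) gives uniform integrability, and (\ref{circle}) dominates the $z$-integral. By (\ref{taylor}) and (\ref{eps}), $\sigma^{-1}$ times the kernel (\ref{kernel}) converges to
\begin{multline*}
\frac1{2\pi\ii}\int_{-\kappa+\ii\mathbb{R}}\frac{e^{\tau(\omega^3-v^3)/3-\beta'\omega^2+(\beta-\alpha)v^2}}{(\omega-v)(\omega'-v)}\\
\times\mathbb{E}\big[e^{vB(2\alpha)+(\omega'-v)X_\infty}\big]\,\mathbb{E}\big[e^{v\tilde B(2\beta'-2\beta)+(\omega-v)Y_\infty}\big]\,dv
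\end{multline*}
for $\omega,\omega'\in e^{\pm\ii\pi/3}\mathbb{R}_+$. Thus the probability of our event has a limit, and this limit depends only on $\alpha$, $f$, $\tau$ and the numbers $\beta_k,\beta_k',\ell_k$.

\medskip\noindent\emph{Step 4: identification.} It suffices to compute the limit for one sequence of systems with these data. Take $\sL=d^2/dx^2$, $\sigma=n^{1/3}/2$, $a=0$, $a'=2\alpha n^{2/3}$ and $t=n\tau/2$. The eigenvalues on $(0,y)$ are $\pi^2j^2/y^2$. So $M(y)$, $V(y)$ and $K(y)$ equal $y/2$, $y/4$ and $y/16$ up to $O(1)$, and
\[
\fu_t(y)=\frac{y-2n\tau}{2n^{2/3}}+o(1),\qquad\fh_t(y)=\frac{y-n\tau-\sN_t(y)}{n^{1/3}}+o(1).
\]
Choose the $J_k$ accordingly. With $f_n=\max(f,-\log n)$, define the initial configuration in $[0,a']$ by
\[
\sN_0(y)=\Big\lceil\min_{y\le y'\le a'}\Big(y'-n^{1/3}f_n\big(y'/2n^{2/3}\big)\Big)\Big\rceil,\qquad0\le y\le a' .
\]
Then $\fh_0$ converges to $f$ on $[0,a']$.

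Let $\mathsf{W}(i,j)$ be the last passage value across standard Brownian motions from line $i$ at time $0$ to line $j$ at time $\tau$. By Skorokhod's formula and scaling, we may take $\sx_j(t)=\max_i(x_i+\sqrt n\,\mathsf{W}(i,j))$. Only the labels $i\le\sN_0(a')$ matter here, since all later particles start at $a'$. These labels are $O(n^{2/3})$.

We use \cite[Theorem 1.5]{DOV} and the continuity of $\mathcal{L}$. They give a coupling in which, uniformly for $i$ and $j-n\tau$ of order $n^{2/3}$, and with an error that tends to $0$ in probability,
\[
\frac{\sqrt n\,\mathsf{W}(i,j)-(j-i+n\tau)}{n^{1/3}}=\mathcal{L}\Big(-\frac{i}{2n^{2/3}},0;-\frac{j-n\tau}{2n^{2/3}},\tau\Big)+o(1).
\]
Consequently, uniformly for bounded $v=(j-n\tau)/(2n^{2/3})$,
\[
\frac{\sx_j(t)-n\tau-j}{n^{1/3}}=\max_u\big(f(u)+\mathcal{L}(-u,0;-v,\tau)\big)+o(1).
\]
(If $f\equiv-\infty$, the left side tends to $-\infty$.) Our event says that, for each $k$, the left side is less than $\ell_k+o(1)$ as $v$ ranges over $[\beta_k,\beta_k']$, up to $o(1)$ at the endpoints. The KPZ fixed point is invariant under reflection \cite[Theorem 4.5]{MQR}. So the limit equals $\mathbb{P}(\max_{[\beta_k,\beta_k']}\fH(\tau,\cdot)<\ell_k\text{ for all }k)$ at every continuity point of this function, as required.
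\end{proof}

\subsection{Distant particles}

Fix real numbers $w>z>0$ and a label $N$. For ordered $x=(x_{i_0},\dots,x_N)$, choose an interval $[c,c']$ containing all the $x_i$. Let $\chi(x)$ be the total weight of the paths on $[c,c']$ that hit $x$, where each path is counted with the factor $\Psi_{\eta(c)}(c;w)\Phi_{\eta(c')}(c';z)$. By (\ref{dyson}) this does not depend on $[c,c']$.

\begin{lem}\label{super}
The process $e^{-(w-z)t}\chi(\sx_{i_0}(t),\dots,\sx_N(t))$ is a non-negative supermartingale.
\end{lem}

\begin{proof}
In this proof $\Psi$, $A$ and $Z$ are taken at the parameter $w$, and $\Phi$ at $z$. Put $\tilde Z_p=Z_p$ for $p<N$ and $\tilde Z_p=\Psi_p$ for $p\ge N$. Taking $c'=x_N$ in (\ref{hit}) gives
\[
\chi(x)=\sum_p\tilde Z_p(x_N)\Phi_p(x_N).
\]
The series converges because $w>z$, and $\chi$ is smooth.

Let $\mathcal{A}=\sum_i\sL_i$, where $\sL_i$ acts on $x_i$. We claim that, for fixed $y$,
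\begin{equation}\label{kolm}
\mathcal{A}A_p(y)=wA_p(y)-A_{p-2}(y),\qquad p\le N .
\end{equation}
The difference of the two sides is a tower in $y$. It vanishes for $p<i_0$, since $\Psi_{p-2}=w\Psi_p$. For $p\ge i_0$ it vanishes at $y=x_p$. Indeed, by (\ref{AZ}), both $A_p(y)$ and $\sL_iA_p(y)$ with $i\ne p$ vanish there, while $\sL_pA_p(y)=-A_{p-2}(x_p)$. So (\ref{kolm}) follows by induction on $p$. Subtracting it from $0=w\Psi_p-\Psi_{p-2}$ gives $\mathcal{A}Z_p=wZ_p-Z_{p-2}$.

For $i_0<i<N$, the derivative of $A_i(y)$ in $x_i$ is $-\rho_i(x_i)A_{i-1}(x_i)$, which vanishes when $x_i=x_{i-1}$. The same is then true of the derivative of $\chi$. Differentiating in $x_N$, the series telescopes, and we get
\[
\partial_N\chi=A_{N-1}\Phi_N,\qquad\sL_N\chi=A_{N-2}\Phi_N-A_{N-1}\Phi_{N+1},
\]
with all functions evaluated at $x_N$. In particular $\partial_N\chi=0$ when $x_N=x_{N-1}$. Finally, $\Phi_{p+2}=z\Phi_p$ gives
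\[
(w-z)\chi=\sum_p(w\tilde Z_p-\tilde Z_{p-2})\Phi_p=\sum_{i<N}\sL_i\chi+A_{N-2}\Phi_N+A_{N-1}\Phi_{N+1}.
\]
Hence $\mathcal{A}\chi=(w-z)\chi-2A_{N-1}\Phi_{N+1}\le(w-z)\chi$. In It\^o's formula the reflection terms vanish. The process is thus a non-negative local supermartingale, and so a supermartingale.
\end{proof}

\begin{prop}\label{tail}
Let $\sigma\to\infty$, and let $t$ and $J$ satisfy (\ref{windows}). Let $R\ge2$. Suppose that, for all $i$,
\[
M(x_i)-\tfrac i2\le C_0\,\sigma\,(1+|\fu_0(x_i)|).
\]
Suppose also that either $\fu_0(x_i)\ge R-1$ for all $i$, or $\fu_0(x_i)\le1-R$ for all $i$. Then
\[
\limsup_{n\to\infty}\mathbb{P}\Big(\max_J\fh_t\ge-\frac R2\Big)\le Ce^{-R/2},
\]
where $C$ does not depend on $R$.
\end{prop}

\begin{proof}
Take $w=e^{(\nu+1/2)/\sigma}$ and $z=e^{(\nu-1/2)/\sigma}$, where $2\nu=-(C_0+2)$ in the first case and $2\nu=C_0+2$ in the second. The event involves only finitely many labels, so we keep the particles up to a suitable label $N$.

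Put $D_y=D_{(x_*,y)}$ for $y\ge x_*$ and $D_y=1/D_{(y,x_*)}$ for $y<x_*$. Define
\[
\Theta(i,y)=\log D_y(w)-\log D_y(z)-\frac i{2\sigma},\qquad
\Xi=\frac{\psi^0(x_*;w)\,\varphi^0(x_*;z)}{(1-z/w)\,\psi^0(x_*;1)\,\varphi^0(x_*;1)} .
\]
By Lemma \ref{spectral} and (\ref{approx}), the ratio $\psi^e(y;w)/\psi^e(y;1)$ equals $D_y(w)\psi^0(x_*;w)/\psi^0(x_*;1)$ up to a bounded factor, uniformly in $y$ and $e$. The same holds for $\varphi$ at $z$, with $1/D_y(z)$ in place of $D_y(w)$. The second derivative of $\log(1-p+pe^\theta)$ is $p(1-p)e^{O(|\theta|)}$. Hence, for every interval $I$ and $\theta=O(1/\sigma)$,
\begin{equation}\label{second}
\log D_I(e^\theta)=\theta M(I)+\tfrac12\theta^2V(I)\big(1+O(1/\sigma)\big).
\end{equation}

\noindent\emph{Upper bound at time $0$.} For $m\in\mathbb{Z}$ let $c_m$ be the smallest point with $\fu_0(c_m)=m$. A path that hits $x$ does so in one of the boxes $[c_m,c_{m+1}]$. Fix a box $[c,c']$ that contains a particle. Consider the walk on this box, and let $P=\lceil\frac12\min(i-\eta(x_i))\rceil$, the minimum being over the particles in the box. Summing over even shifts as in Proposition \ref{formula}, the paths that hit in this box have total weight
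\[
\frac1{1-z/w}\,\mathbf{E}\bigg[\Big(\frac zw\Big)^P\frac{\Psi_{\eta(c)}(c;w)\,\Phi_{\eta(c')}(c';z)}{\Psi_{\eta(c)}(c;1)\,\Phi_{\eta(c')}(c';1)}\bigg]
\le C\,\Xi\,\mathbf{E}\bigg[\Big(\frac zw\Big)^Pz^{\eta(c')/2}\frac{D_c(w)}{D_{c'}(z)}\bigg].
\]
Let $i$ attain the minimum in $P$. As $V(c,c')=O(\sigma^2)$, (\ref{second}) gives
\begin{align*}
\log D_c(w)&=\log D_{x_i}(w)-M(c,x_i)\log w+O(1),\\
\log D_{c'}(z)&=\log D_{x_i}(z)+M(x_i,c')\log z+O(1).
\end{align*}
So the logarithm of the last integrand is $\Theta(i,x_i)+\xi(x_i)/\sigma+\xi(c')\log z+O(1)$. By Lemma \ref{walk}(a), the box contributes at most $C\,\Xi\max_ie^{\Theta(i,x_i)}$ to $\chi(x)$, where the maximum is over its particles.

By (\ref{second}) and the choice of $\nu$, uniformly in $i$,
\[
\Theta(i,x_i)=\frac{M(x_i)-i/2}{\sigma}+(2\nu+o(1))\,\fu_0(x_i)\le C_0-|\fu_0(x_i)| .
\]
Summing over the boxes gives $\chi(x)\le C\,\Xi\,e^{-R}$.

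\medskip\noindent\emph{Lower bound at time $t$.} Suppose that $\fh_t(y)\ge-R/2$ for some $y\in J$, and let $i=\sN_t(y)$. Since $\sx_i(t)\ge y$, every path with $\eta(y)\ge i$ hits $\sx(t)$. Using $\psi^0\varphi^0+\psi^1\varphi^1=1$ at the parameter $1$, we obtain
\[
\chi(\sx(t))\ge\sum_{p\ge i}\Psi_p(y;w)\Phi_p(y;z)\ge C^{-1}\Xi\,e^{\Theta(i,y)} .
\]
By the definition of $F$ and by (\ref{taylor}),
\[
\Theta(i,y)-(w-z)t=\fh_t(y)-\log F_{(x_*,y)}(w)+\log F_{(x_*,y)}(z)\ge-\frac R2-C .
\]
So $e^{-(w-z)t}\chi(\sx(t))\ge C^{-1}\Xi\,e^{-R/2}$ on our event. Lemma \ref{super} and Markov's inequality finish the proof.
\end{proof}

\subsection{General initial conditions and several times}\label{S33}

We need two standard facts. First, drive the systems with different initial conditions by the same Brownian motions, and regard absent particles as lying at $-\infty$. Then the solution started from the coordinatewise maximum of two configurations is the maximum of the two solutions. To see this, change variables so that the diffusion coefficient is constant. The difference of two solutions of the $i$-th equation then has finite variation. Their maximum therefore solves the same equation, with the maximum of the two barriers, and we conclude by induction on $i$. In particular the dynamics is monotone.

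Second, for fixed times $s<\tau$, almost surely $\mathcal{L}(u,s;v,\tau)=-(u-v)^2/(\tau-s)+O(\log^2(2+|u|+|v|))$; see \cite[Corollary 10.7]{DOV}. Hence $\fH(\tau,\cdot)$ is continuous and grows at most linearly. Moreover, for $v$ in a compact set, the variational formulae below are unchanged when $u$ is restricted to a large enough random interval.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: reduction to a tame environment.} For each $n$ choose $N$ so large that, for all $k$ and $y\in J_k$, the inequality $\sN_{t_k}(y)>N$ forces $\fh_{t_k}(y)<-n$. Move all particles with label above $N$ to $x_N$. This does not affect the particles up to $N$, and it lowers $\fh_0$. If $N$ grows fast enough, $\fh_0$ still converges to $f$.

Next choose a compact interval that contains $x_*$ and the $J_k$, and in which the particles up to $N$ stay until time $\max_kt_k$ with probability at least $1-1/n$. Keep $\rho_0$ and $\rho_1$ on this interval and extend them to a tame environment. In both the old and the new environment, $V\le M$ gives
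\[
\fh_0(y)\le\fh_0(x_{i_0})-2\sigma\big(\fu_0(x_{i_0})-\fu_0(y)\big)+O(1/\sigma),\qquad y\le x_{i_0}.
\]
So the hypotheses on $\fh_0$ survive, with a larger $C_0$. We may thus assume that the environment is tame. Then $V$ is a continuous map of $\mathbb{R}$ onto $\mathbb{R}$.

\medskip\noindent\emph{Step 2: one time.} Suppose that all $t_k$ equal $t$. Fix a large $R$, and choose $a<a'$ with $\fu_0(a)=-R$ and $\fu_0(a')=R$. The initial configuration is the maximum of the three configurations
\[
\big(\min(x_i,a)\big)_{i\ge i_0},\qquad\big(\min(x_i,a')\big)_{i\ge\sN_0(a)},\qquad(x_i)_{i\ge\sN_0(a')} .
\]
Hence $\fh_t$ is the maximum of the three corresponding height functions. Proposition \ref{tail} applies to the first and third. With asymptotic probability at least $1-Ce^{-R/2}$, they stay below $-R/2$ on all the $J_k$.

The initial height of the second configuration agrees with $\fh_0$ on $[a,a']$. By compactness of the space of hypographs, every subsequence has a further subsequence along which this height converges on $[a,a']$ to some $f_R$. We have $f_R\le f$, with equality on $(-R,R)$. Proposition \ref{compact} gives convergence to the KPZ fixed point started from $f_R$. On a compact set this agrees with $\fH(\tau,\cdot)$ with probability tending to $1$ as $R\to\infty$. The theorem follows for one time.

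\medskip\noindent\emph{Step 3: several times.} We use induction on the number of distinct $\tau_k$, together with a comparison of a familiar type; see for example \cite{DZ}. Let $\tau'<\tau$ be the two largest values, and let $t'$ and $t$ be the corresponding times. Then $t'<t$ for large $n$, since $V-K$ is almost non-decreasing. Let $W^n$ be the vector of observed maxima at time $t$, and $O^n$ the vector of all earlier ones. Let $W$ and $O$ be their counterparts for $\fH$.

Fix an integer $R$. For rational $q\in[-R,R]$ let $c_q$ be the smallest point with $\fu_{t'}(c_q)=q$. At time $t'$, replace the configuration by
\[
\big(\min(\sx_i(t'),c_R)\big)_{i\ge\sN_{t'}(c_{-R})},
\]
and run it up to time $t$ with the same Brownian motions. Let $W^n_R$ be the resulting vector of maxima. By monotonicity, $W^n_R\le W^n$.

By the induction hypothesis, $O^n$ converges jointly with the maxima of $\fh_{t'}$ over all the intervals $[c_q,c_{q'}]$. By Skorokhod's representation we may take this convergence to be almost sure. Then $\fh_{t'}$ converges on $[c_{-R},c_R]$, in the sense of Definition \ref{conv}, to the restriction of $\fH(\tau',\cdot)$ to $[-R,R]$.

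Now restart the clock at $t'$ and move the origin to $c_0$. Since $V(c_0)=t'$, this changes $\fu$ by $o(1)$. After an even shift of the labels it changes $\fh$ by $o(1)$ as well. Also $K(c_0)/\sigma^3\to\tau'$. So the Markov property and Proposition \ref{compact} give $(O^n,W^n_R)\to(O,W_R)$ in law. Here $W_R$ is the vector of maxima of
\[
v\mapsto\max_{|u|\le R}\big(\fH(\tau',u)+\mathcal{L}(u,\tau';v,\tau)\big),
\]
and we have used that $\mathcal{L}$ has independent increments. By metric composition, $W_R$ increases to $W$ almost surely as $R\to\infty$.

Step 2 gives $W^n\to W$ in law. Therefore, in each coordinate,
\[
\lim_{n\to\infty}\mathbb{E}\big|\arctan W^n-\arctan W^n_R\big|=\mathbb{E}\big[\arctan W-\arctan W_R\big],
\]
and the right side tends to $0$ as $R\to\infty$. Hence $(O^n,W^n)\to(O,W)$ in law.
\end{proof}

\section{Tracy--Widom fluctuations: proofs}\label{S4}

\begin{proof}[Proof of Corollary \ref{TW}]
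Suppose that $K\to\infty$ and take $\sigma=K^{1/3}$. We have $\fh_0(y)=-\infty$ for $y>x_*$. For $y\le x_*$ we have $\fh_0(y)=(M(y)-\frac12)/\sigma\le2\sigma\fu_0(y)\le0$. So $\fh_0$ converges to the narrow wedge, which equals $0$ at the origin and $-\infty$ elsewhere. Since $M-V=\sum_jp_j^2$, the variable in question is $\fh_t(b)$, and $\fu_t(b)=0$. By Theorem \ref{main} it converges to $\mathcal{L}(0,0;0,1)$, whose law is $F_2$.

Conversely, the variable lives on a lattice of spacing $1/(2K^{1/3})$. If $K$ stays bounded along a subsequence, it cannot converge to a continuous law.
\end{proof}

\begin{proof}[Proof of Corollary \ref{top}]
We use the last proposition of \cite[Section 5.1]{A}. It states that if the alternating dynamics on a half array with $2N-1$ rows is started from the Gibbs measure attached to $\mathsf{z}(0)$, then its top row has the law of $\mathsf{z}$. The rightmost entries of the rows solve (\ref{sde}) with $i_0=1$. Thus $\mathsf{z}_N(t)$ has the law of $\sx_{2N-1}(t)$, for a random initial configuration in $(0,x_*]$. Place all further particles at $x_*$, and take $\sigma=K^{1/3}$.

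For $y\le x_*$ we have $\fh_0(y)\le0$, and $\fu_0(y)\to0$ uniformly. Also $\fh_0(x_1)\to0$, and $\fh_0=-\infty$ to the right of $x_*$. So every sequence of such configurations converges to the narrow wedge. Finally,
\[
\{\sx_{2N-1}(t)<b\}=\{\sN_t(b)>2N-1\}=\{\fh_t(b)<s+o(1)\},
\]
and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bounded}]
On any interval of length at most $2$, the densities $\mathfrak{s}'$ and $\mathfrak{m}$ can be normalised to lie between two fixed positive constants. By Feller's test, neither diffusion explodes. By the min-max principle, $\mu_j\ge cj^2$ on such intervals, and $\mu_1\le C$ on unit intervals. Proposition \ref{additive} then gives $M(y)\le C'y$ for large $y$.

For the lower bound take $x_*=0$. Imposing a Dirichlet condition at an interior point can only lower the eigenvalue counting function, and lowers it by at most one. Cutting $(0,y)$ into unit intervals shows that at least $\lfloor y\rfloor$ eigenvalues are at most $C$. Cutting it into intervals of length at most $2$ shows that at most $y/2$ eigenvalues are below $c$. So at least $y/2-1$ eigenvalues lie in $[c,C]$, and $K(y)\ge c'y$ for large $y$. Since $K\le V\le M$, the first claim follows.

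In the stationary ergodic case, $K$ plus an absolute constant is subadditive, by Proposition \ref{additive}. Kingman's theorem shows that $K(y)/y$ converges almost surely. The limit is invariant under translations, hence constant, and it is at least $c'$. The last claim now follows from Corollary \ref{TW}.
\end{proof}

\end{document}
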